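\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}
\newcommand{\w}{\mathbf w}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fW}{\mathfrak W}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Lim}{Lim}

\title[The sine-Gordon model for $\beta^2<8\pi$]{Local nets and a vacuum state for the sine-Gordon model in the full subcritical regime}
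\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Haag-Kastler net of von Neumann algebras of the massless sine-Gordon model is constructed on Minkowski space for all $\beta^2<8\pi$ and all values of the coupling constant. Earlier Lorentzian constructions require $\beta^2<4\pi$. The local S-matrices are unitary, only their phase is renormalized, and their perturbation series converges for couplings in a Gevrey class. In the same range, the subnet of periodic observables, which are the observables of the massive Thirring model, is shown to have a locally normal, Poincar\'e invariant state of positive energy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The ultraviolet behaviour of the sine-Gordon model, with Lagrangian $\frac12(\partial\Phi)^2+2\lambda\no{\cos\beta\Phi}$, depends on $\beta$. For $\beta^2<4\pi$ normal ordering removes all divergences. For $4\pi\le\beta^2<8\pi$ neutral clusters of vertex operators give divergent contributions to the vacuum energy, in a number of orders which grows without bound as $\beta^2\to8\pi$ \cite{BGN,NRS}. At $8\pi$ the interaction becomes marginal. Under Coleman's correspondence \cite{Coleman} with the massive Thirring model, the value $4\pi$ is the free Dirac field, so the finite regime covers only one sign of the fermionic coupling.

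Most rigorous work on the model is Euclidean. The finite regime was treated by Fr\"ohlich, Seiler and Park \cite{Fro,FS,FP}. In finite volume, the measure has recently been constructed for all $\beta^2<8\pi$ by Pelai\v c \cite{Pel} and by Bonnefont, Rajam\"aki and Vargas \cite{BRV}. In infinite volume, Gubinelli and Meyer \cite{GM} reach $\beta^2<6\pi$ with an added mass term, and Bauerschmidt and Webb \cite{BW} treat the massless model at $\beta^2=4\pi$. A preprint of Bhattacharya \cite{Bha} concerns the marginal theory at $8\pi$, where the kinetic term has to be renormalized.

In Lorentzian signature, Bahns and Rejzner \cite{BR} proved convergence of the perturbative S-matrix for $\beta^2<4\pi$. In that regime Bahns, Fredenhagen and Rejzner \cite{BFR} obtained unitary S-matrices in the Derezi\'nski-Meissner (DM) representation \cite{DM}, constructed the net of local von Neumann algebras, and related it to the Thirring model. They left open the existence of a vacuum representation. Later work on thermal states \cite{BPR} and on the stress tensor \cite{FC} also assumes $\beta^2<4\pi$. The restriction arises because these authors estimate absolute values of time ordered kernels, which from $4\pi$ on are not integrable across light cones.

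In this paper the restriction is removed, and a vacuum is constructed. For every $0<\beta^2<8\pi$ we obtain unitary local S-matrices in the DM representation, for all smooth compactly supported couplings, which satisfy causal factorization and the field equation (Theorem~\ref{thm:S}). For Gevrey couplings they are the sums of their perturbation series. They generate, for every real $\lambda$, a net which satisfies the Haag-Kastler axioms (Theorem~\ref{thm:net}). Its subnet of $2\pi/\beta$-periodic observables has a locally normal, Poincar\'e invariant state which satisfies the spectrum condition (Theorem~\ref{thm:vac}). We do not prove uniqueness of this state or a mass gap.

The main idea is to rotate the time variables by a small angle $s$. The kernels then behave like those of a Euclidean Coulomb gas, at a cost $s^{-Mn}$ in order $n$. Taylor's formula in $s$ trades this cost for derivatives of the coupling, which are harmless in a Gevrey class close to the analytic one. The resulting bound and unitarity give, by interpolation, an estimate of the interaction by the free energy which is linear in the volume. This estimate yields both the extension to smooth couplings and the vacuum.

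Several tools are borrowed. Complex metrics were used for power counting by Zimmermann \cite{Zim}, and the passage to boundary values follows the proof of \cite[Theorem 3.1.15]{Hor}. Renormalization is done as by Epstein and Glaser \cite{EG}. Electrostatic inequalities of Onsager type, and the cancellation of the dipole moment of neutral clusters, are familiar from the Euclidean theory (see \cite{LRV,BRV}). The net is defined by the algebraic adiabatic limit \cite{BF}, and the time-slice argument is that of Chilian and Fredenhagen \cite{CF}. The route from a bound on the energy density to a locally normal vacuum is due to Glimm and Jaffe \cite{GJ}.

The paper is organized as follows. Section 2 describes the free field and proves an operator form of Onsager's inequality. Section 3 constructs and estimates the time ordered products. Section 4 treats the S-matrices and the net, and Section 5 the Thirring observables and their vacuum. An elementary integral is estimated in the appendix.

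\section{The free field and its vertex operators}

\subsection{Two representations}
We set $\hbar=1$, $x=(t,\x)$, $\Box=\partial_t^2-\partial_\x^2$ and $\la f,h\ra=\int fh$ for test functions. The propagators are $\Delta_R(x)=-\frac12\mathbf 1_{t>|\x|}$, $\Delta_A(x)=\Delta_R(-x)$ and $\Delta=\Delta_R-\Delta_A$, and $[\Phi(x),\Phi(y)]=i\Delta(x-y)$. Throughout,
\[
\kappa_0=\beta^2/4\pi\in(0,2),
\]
and $C$ denotes constants which may change from line to line.

Let $\cF$ be the Fock space over $L^2(\R,dk/4\pi|k|)$, with vacuum $\Omega_0$ and field $\varphi$, defined on test functions with vanishing integral. Fix a real test function $\psi$ with integral $1$. The DM representation of the Weyl operators $W(f)=e^{i\Phi(f)}$ acts on $\cH=L^2(\R;\cF)$ by
\begin{equation}\label{DM}
(W(f)\Psi)(p+a)=e^{-i(p+a/2)\la f,\Delta\psi\ra}e^{i\varphi(f-a\psi)}\Psi(p),\qquad a=\textstyle\int f .
\end{equation}
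It is an irreducible Fock representation, and its equivalence class does not depend on $\psi$ \cite{DM,BFR}. We write $\fW(\cO)$ for the von Neumann algebra generated by the $W(f)$ with $\supp f\subset\cO$.

With counting measure in place of $dp$, the same formula defines a non-regular representation on $\cH_\bullet=\bigoplus_{p\in\R}\cF_p$, where each $\cF_p$ is a copy of $\cF$. We write $\Omega$ for the vector $\Omega_0\in\cF_0$. The estimates are simpler on $\cH_\bullet$, and we return to $\cH$ in Section~\ref{sec:DM}.

\subsection{Coherent vectors}
A complex point is a pair $z=(z^+,z^-)\in\mathbb C^2$. The real point $x$ corresponds to $z^\pm=i(t\pm\x)$. The two-point function is the boundary value of
\[
\Delta_+(z_1,z_2)=-\frac1{4\pi}\bigl(\log z_{12}^++\log z_{12}^-\bigr),\qquad z_{12}=z_1-z_2,\quad\re z^\pm_{12}>0 .
\]
A \emph{charge distribution} $\mu$ is the sum of a real test function and a finite real combination of point masses at points with $\re z^\pm<0$. We extend $\Delta_+$ bilinearly. We write $\mu^*$ for the image of $\mu$ under $z\mapsto-\bar z$, and $\mu_\theta$ for its image under $z^\pm\mapsto z^\pm-\theta$.

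Put $\hat\delta_z(k)=\exp(|k|z^\mp)$ for $\pm k>0$, and define $\hat\mu$ by linearity. If $\mu$ has total charge $a$, let $E(\mu)\in\cF_a$ be the exponential vector of $i(\hat\mu-a\hat\psi)$, multiplied by $\exp(a\Delta_+(\psi,\mu)-\frac{a^2}2\Delta_+(\psi,\psi))$. For neutral distributions $\la\hat\mu',\hat\mu\ra=\Delta_+(\mu'^*,\mu)$, so the rules for exponential vectors give
\begin{equation}\label{gram}
\la E(\mu'),E(\mu)\ra=e^{\Delta_+(\mu'^*,\mu)},\qquad
W(\mu)E(\nu)=e^{-\frac12\Delta_+(\mu^*,\mu)-\Delta_+(\mu^*,\nu)}E(\mu+\nu).
\end{equation}
The first formula holds for equal total charges, and otherwise the scalar product is zero. The second agrees with \eqref{DM} for test functions and defines a unitary $W(\mu)$ in general.

The proper orthochronous Poincar\'e group acts by $U(\Lambda)E(\mu)=E(\Lambda_*\mu)$. The translations are $U(x)=e^{i(tP_0-\x P_1)}$, where $|P_1|\le P_0$ and $e^{-\theta P_0}E(\mu)=E(\mu_\theta)$. Let $\cD_0$ be spanned by the $E(\mu)$ with point masses only. The differences $\hat\delta_z-\hat\delta_{z'}$ have dense real span, because a holomorphic function with vanishing real part is constant. So $\cD_0$ is dense. Being translation invariant, it is a core for $P_0$.

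\subsection{An electrostatic inequality}
Let $\mu=\beta\sum_j\sigma_j\delta_{z_j}$ with $\sigma_j=\pm1$ and $-\theta<\re z_j^\pm<0$. The operator $\cV(\mu)=\no{e^{i\Phi(\mu)}}\,e^{-\theta P_0}$ is defined on $\cD_0$ by
\[
\cV(\mu)E(\nu)=e^{-\Delta_+(\mu,\nu_\theta)}E(\mu+\nu_\theta).
\]
By \eqref{gram} it has the formal adjoint $\cV(-(\mu^*)_\theta)$. For a set $A$ of indices we put $q_A=\sum_{j\in A}\sigma_j$.

\begin{lemma}\label{lem:ons}
Let the indices be partitioned into clusters $A$, and let $0<h_A\le r_A$. Suppose that $h_A-\theta\le\re z_j^\pm\le-h_A$ and $|z^\pm_{ij}|\le r_A$ for $i,j\in A$, and that $|z_{ij}^\pm|\ge h_A+h_{A'}$ for $i\in A$, $j\in A'\ne A$. Let $X$ be the product of $|z_{ij}^+z_{ij}^-|^{\kappa_0\sigma_i\sigma_j}$ over the unordered pairs in different clusters. Then
\[
X\,\|\cV(\mu)\|\le\prod_Ar_A^{-\kappa_0q_A^2}(3r_A/h_A)^{\kappa_0|A|^2}.
\]
\end{lemma}
\begin{proof}
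Call the right hand side $b$, and consider $X^{2m}\la E(\nu),(\cV^*\cV)^mE(\nu)\ra$. This is the product of two Boltzmann factors of neutral Coulomb systems, one in the $z^+$-plane and one in the $z^-$-plane. Each system consists of $-\nu^*$, of $2m$ alternating copies of $\mu$ and its mirror image in consecutive strips of width $\theta$, and of a translate of $\nu$. The only pairs omitted are those within a single cluster and within either copy of $\nu$.

Spread each charge of a cluster $A$ uniformly over a circle of radius $h_A$, and each charge of $\nu$ over a small fixed circle. By Newton's theorem the included interactions do not change. The logarithmic energy of a neutral measure is nonnegative. So in each plane, each copy contributes at most
\[
\exp\Bigl(-\frac{\kappa_0}2\sum_A\sum_{i,j\in A}\sigma_i\sigma_jL_{ij}\Bigr),
\]
where $L_{ij}\in[\log h_A,\log3r_A]$ is the mean of $\log|z-z'|$ over the two circles. The expression considered is therefore at most $C_\nu b^{2m}$.

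By the triangle inequality such a bound holds for every unit vector $\Psi\in\cD_0$. The Schwarz inequality gives $\|\cV\Psi\|^2\le\la\Psi,(\cV^*\cV)^m\Psi\ra^{1/m}$ when $m$ is a power of $2$. Let $m\to\infty$.
\end{proof}

Taking a single cluster, we see that $\cV(\mu)$ is bounded locally uniformly in the $z_j$. Hence it is holomorphic in norm.

\section{Time ordered products}

Fix $0<\delta<1-\kappa_0/2$. Put $N=\lfloor2/(2-\kappa_0)\rfloor$, and choose $\kappa_1\in(\kappa_0,2-2\delta)$ such that
\begin{equation}\label{N}
N(2-\kappa_1)<2<(N+1)(2-\kappa_1).
\end{equation}
We let the exponent $\kappa$ of the kernels vary in the strip $\Sigma=\{0<\re\kappa<\kappa_1\}$. We call $\kappa$ \emph{small} if $\re\kappa$ lies below a bound which depends on the number of points. Identities will be checked for small $\kappa$ and continued to $\kappa_0$.

\subsection{Renormalized kernels}
For $\re\eta>0$ let $Q_\eta(x)=\x^2+\eta^2t^2$. For $x\neq0$ this avoids $(-\infty,0]$, and $|Q_\eta(x)|\ge C^{-1}(\re\eta)^2|x|^2$ if $\frac12\le|\eta|\le2$. For a set $I$ of indices with signs $\sigma_j$, the bare kernel
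\[
K^{\rm b}_I=\prod_{i<j}Q_\eta(x_i-x_j)^{\kappa\sigma_i\sigma_j}
\]
is locally integrable for small $\kappa$. For such $\kappa$ we define the measure
\begin{equation}\label{KR}
K_I=\sum_{\mathcal P}K^{\rm b}_{I\setminus\bigcup\mathcal P}\prod_{B\in\mathcal P}\bigl(-c_{|B|}(\kappa)\,\eta^{1-|B|}\delta_B\bigr).
\end{equation}
Here $\mathcal P$ runs over the families of disjoint nonempty sets $B\subset I$ with $q_B=0$ and $|B|\le N$, and $\delta_B$ is Lebesgue measure on the diagonal of the points in $B$.

The constants $c_n$ are fixed inductively. Regard $K_I$, $|I|=n$, as an even measure $k_I$ in the differences $\xi=(x_j-x_n)_{j<n}$. Let $k_I^0$ be the same sum without the term $\mathcal P=\{I\}$. Choose a real test function $\chi(\xi)$ which is even, invariant under permutations of the points, and equal to $1$ near $0$. For neutral $I$ with $n\le N$ put $c_n(\kappa)=\la k^0_I,\chi\ra|_{\eta=1}$. This number is real for real $\kappa$.

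Two properties follow by inspection. First, for $y>0$, replacing $\eta$ by $y\eta$ is the same as replacing all $t_j$ by $yt_j$. Hence
\begin{equation}\label{scale}
\eta\,\partial_\eta K_I=\sum_jt_j\partial_{t_j}K_I .
\end{equation}
Second, let $I$ be partitioned into sets $A$. Where points in different sets are distinct,
\begin{equation}\label{fact}
K_I=\prod_AK_A\prod_{i<j\text{ in different sets}}Q_\eta(x_i-x_j)^{\kappa\sigma_i\sigma_j},
\end{equation}
because a neutral set of coinciding points does not interact with the others. We write $\|F\|_{M,r}=\max_{|\alpha|\le M}r^{|\alpha|}\|\partial^\alpha F\|_\infty$.

\begin{lemma}\label{lem:ren}
$K_I$ extends to a distribution which is holomorphic in $\kappa\in\Sigma$ and in $\eta$ with $\re\eta>0$. With $\kappa'=\re\kappa$ put
\[
d_I=\kappa'q_I^2+|q_I|(2-\kappa')+(|I|-|q_I|)(2-\kappa_1).
\]
Let $\frac12\le|\eta|\le2$, and let all variables of $F$ be confined to one disc of radius $r\le R$. Then
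\[
|\la K_I,F\ra|\le C(\re\eta)^{-M}r^{d_I}\|F\|_{M,r}.
\]
Here $M$ depends only on $|I|$, and $C$ depends on $|I|$ and $R$ and is locally bounded in $\kappa$.
\end{lemma}
\begin{proof}
We use induction on $n=|I|$, the case $n=1$ being trivial. The bound is equivalent to the same bound for $k_I$, with $d_I-2$ in place of $d_I$.

Suppose first that $F$ is supported in a shell $|\xi|\sim\rho$. Use a partition of unity, scaled from the unit shell, on each piece of which $I$ splits into two sets $A,A'$ at a distance of order $\rho$. Then \eqref{fact} and the induction hypothesis provide the continuation. Since $d_A+d_{A'}+2\kappa'q_Aq_{A'}\ge d_I$, they also give
\begin{equation}\label{shell}
|\la k_I^0,F\ra|\le C(\re\eta)^{-M}\rho^{d_I-2}\|F\|_{M,\rho}.
\end{equation}
If $q_I\ne0$ or $n>N$, then $k_I=k_I^0$ and $d_I>2$. For small $\kappa$ the measure $k_I^0$ has no mass at $0$, so it is the sum of its parts in dyadic shells. By \eqref{shell} this sum converges throughout $\Sigma$ and obeys the asserted bound.

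Now let $q_I=0$ and $n\le N$, so that $0<d_I<2$. We may assume that $F$ is even. For small $\kappa$,
\[
\la k_I,F\ra=\la k^0_I,F-F(0)\chi\ra+b(\eta)F(0),\qquad b(\eta)=\la k^0_I,\chi\ra-c_n\eta^{1-n}.
\]
Since $F$ is even, $F-F(0)$ vanishes to second order at $0$. In the first term, a shell with $\rho\le r$ therefore contributes the order $\rho^{d_I-2}(\rho/r)^2$, and a shell with $\rho>r$ the order $\rho^{d_I-2}$. Both sums are of order $r^{d_I-2}$. For the second term we have $b(1)=0$, and scaling of the time variables gives
\[
\eta\,\partial_\eta\bigl(\eta^{n-1}b\bigr)=-\eta^{n-1}\la k_I^0,\xi_t\cdot\partial_{\xi_t}\chi\ra ,
\]
where $\xi_t$ collects the time components of $\xi$. The test function on the right vanishes near $0$. So \eqref{shell}, integrated from $1$ to $\eta$, continues and bounds $b$.
\end{proof}

By analytic continuation, \eqref{scale} and \eqref{fact} hold in all of $\Sigma$. The kernels do not depend on $\delta$ or $\kappa_1$.

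\subsection{Rotation of the time variables}\label{sec:words}
A \emph{block} is a symbol for the time ordered ($\epsilon=1$) or anti-time ordered ($\epsilon=-1$) product of vertex operators $\no{e^{i\sigma_j\beta\Phi}}$, smeared with test functions $g_j$. A \emph{word} $\w$ is a formal product of blocks, and we put $G=\bigotimes_jg_j$. The adjoint word $\w^*$ is obtained by reversing the order of the blocks, changing all signs $\epsilon$ and $\sigma_j$, and conjugating the $g_j$.

We need estimates for many words in distant regions at once. Fix $R$ and $m$, and let $\w=\w_1\cdots\w_L$. Here $\w_l$ has $n_l$ points and at most $m$ blocks, and its test functions are supported in the square $|t|,|\x-\x_l|\le R$. The $\x_l$ have mutual distances at least $\ell$. Every word has this form with $L=1$.

Given angles $0<s_l\le1$, we map a point of the $b$-th block of $\w_l$ to
\begin{equation}\label{rot}
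z^\pm=i(\tau\pm\x),\qquad\tau=t_b+e^{-i\epsilon s_l}(t-t_b),\qquad t_b=\epsilon\, b\,(2R+1).
\end{equation}
Then $\re z^\pm=(\epsilon t-b(2R+1))\sin s_l$. This is at most $-\sin s_l$, and it drops by at least $\sin s_l$ from one block to the next. Within a block,
\[
z_{ij}^+z_{ij}^-=Q_\eta(x_i-x_j),\quad\eta=i\epsilon e^{-i\epsilon s_l},\qquad|z_{ij}^\pm|\ge|x_i-x_j|\sin s_l/\sqrt2 .
\]
We take $\ell=\ell(R,m)$ so large that $|z_{ij}^\pm|\ge1$ and $\re(z_{ij}^+z_{ij}^-)>0$ for points of different $\w_l$.

Let $K_{\w,s}$ be the product of the kernels $K_I$ of the blocks, at these values of $\eta$, and of the factors $(z_{ij}^+z_{ij}^-)^{\kappa\sigma_i\sigma_j}$ for pairs in different blocks. We have $\partial_{s_l}\tau=-i\epsilon(t-t_b)\partial_t\tau$. By \eqref{scale} and translation invariance, $K_I$ obeys the corresponding equation. So for every holomorphic function $Y$ of the $z_j$,
\begin{equation}\label{ds}
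\partial_{s_l}\la K_{\w,s}Y,G\ra=\sum_{j\in\w_l}\la K_{\w,s}Y,D_jG\ra,\qquad D_jg=i\epsilon\,\partial_t\bigl((t-t_b)g\bigr).
\end{equation}
We combine this with Taylor's formula. If $F^{(n)}(s)=O(s^{1-n})$, then $F$ has a limit at $0$, and
\begin{equation}\label{taylor}
F(0)=\sum_{k<n}\frac{(-s_0)^k}{k!}F^{(k)}(s_0)+\frac{(-1)^n}{(n-1)!}\int_0^{s_0}s^{n-1}F^{(n)}(s)\,ds .
\end{equation}

\begin{lemma}\label{lem:bv}
The limit $K_\w=\lim_{s\to0}K_{\w,s}$ exists as a distribution and is holomorphic in $\kappa\in\Sigma$. For small real $\kappa$ it is obtained by inserting the counterterms \eqref{KR}, with $\eta=i\epsilon$, into
\begin{equation}\label{wightman}
\prod_{i<j}|(x_i-x_j)^2|^{\kappa\sigma_i\sigma_j}e^{i\pi\kappa\sigma_i\sigma_jo_{ij}} .
\end{equation}
Here $o_{ij}=0$ for spacelike pairs. For timelike pairs, $o_{ij}=1$ or $-1$ according as the orderings in $\w$ put the later point to the left or to the right.

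Consequently $K_\w$ is Poincar\'e invariant. It depends neither on the splitting into the $\w_l$ nor on the centres $t_b$, provided that the real parts drop from block to block as above.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ren} and \eqref{ds}, all $s$-derivatives of $\la K_{\w,s},G\ra$ are bounded by one fixed negative power of the $s_l$, locally uniformly in $\kappa$. Apply \eqref{taylor} in each $s_l$.

For small real $\kappa$ the bare kernels converge almost everywhere to \eqref{wightman}. They are bounded in $L^2_{\rm loc}$ by H\"older's inequality, since $\pm\im z^\pm_{ij}$ is $\x_i-\x_j$ plus a function of the times. This identifies the limit. The last assertions follow by analytic continuation.
\end{proof}

\subsection{The estimate to all orders}
From now on $\kappa=\kappa_0$ unless stated otherwise. Let $0<\theta\le1$ and $s_l\le s_\theta=\theta/((m+1)(2R+1))$. Then $\re z^\pm\ge\sin s_l-\theta$, and we can define the bounded operator
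\[
Y_\w(s)=\Bigl\la K_{\w,s}\,\cV\bigl(\beta\textstyle\sum_j\sigma_j\delta_{z_j}\bigr),G\Bigr\ra .
\]

\begin{prop}\label{prop:main}
There is an integer $M$, depending only on $\beta$ and $\kappa_1$, and a constant $C$, depending also on $R$ and $m$, such that
\[
\|Y_\w(s)\|\le\prod_l(C/s_l)^{Mn_l}\,n_l^{\kappa_1n_l/2}\prod_j\|g_j\|_{C^M}.
\]
\end{prop}
\begin{proof}
\emph{A partition of unity.} Consider one block with $n$ points. Let $\xi_{j,k}$, $k\ge1$, be independent and uniformly distributed in the unit disc. The sum $\sum_k2^{-k}\xi_{j,k}$ has a smooth density $u$ supported in the unit disc. Put $u_r(x)=r^{-2}u(x/r)$.

Let the $y_j^0$ be distributed according to Lebesgue measure on a fixed disc which contains the $2$-neighbourhood of the square. Put $y_j^k=y_j^{k-1}+2^{-k}\xi_{j,k}$, and write $\mathbb E$ for the integral over all these variables. The limit configuration $y^\infty$ has a density which is at most $1$, has bounded support, and equals $1$ near the square.

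At step $k=0,1,\dots$ we \emph{stop} every set $A$ of indices not yet stopped which has the following properties:
\begin{itemize}
\item $|A|\le N$;
\item the points $y^k_j$, $j\in A$, have diameter at most $4\cdot2^{-k}$;
\item their distance from all other $y_i^k$ not yet stopped is at least $10\cdot2^{-k}$.
\end{itemize}
Distinct sets of this kind are disjoint. For $j\in A$ we record $y_j=y_j^k$ and $r_j=r_A=2^{-k}$. The \emph{cell} of the outcome is the set of $x$ with $|x_j-y_j|\le r_j$ for all $j$. In the cell, $|x_j-y_j^k|\le2^{-k}$ at every step up to the stopping of $j$. Hence
\begin{equation}\label{sep}
|x_i-x_j|\ge8\max(r_A,r_{A'})\qquad(i\in A,\ j\in A'\ne A).
\end{equation}

Let $\rho_j(x)$ be the distance from $x_j$ to its $N$-th nearest other point, truncated at $1$, with $\rho_j=1$ if $n\le N$. We claim that in the cell
\begin{equation}\label{stop}
r_j\ge25^{-N}\rho_j(x).
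\end{equation}
Fewer than $N$ other points are closer to $x_j$ than $\rho_j$. So for some $h\in[25^{-N}\rho_j,\rho_j/25]$ no point has a distance from $x_j$ in $[h,25h)$. Let $A$ index the points at distance less than $h$, and choose $k$ with $h\le2^{-k}<2h$. If $j$ has not been stopped before step $k$, then by \eqref{sep} no member of $A$ has been. The set $A$ then meets the three conditions at step $k$. This proves \eqref{stop}. The same argument with $x=y^\infty$ shows that the procedure terminates almost surely.

Given the stopped data, the $y_j^\infty-y_j$ are independent with densities $u_{r_j}$. Therefore
\begin{equation}\label{pou}
\mathbb E\prod_ju_{r_j}(x_j-y_j)=1
\end{equation}
for almost all configurations $x$ near the square. By \eqref{stop} the left side is continuous where no $N+1$ points coincide, so \eqref{pou} holds at all such configurations. Moreover, \eqref{stop} with $x=y^\infty$ and Lemma~\ref{lem:vol} in the appendix give
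\begin{equation}\label{Ebound}
\mathbb E\prod_jr_j^{-\kappa_1}\le C^nn^{\kappa_1n/2}.
\end{equation}

\emph{The contribution of a cell.} Choose a cell for each block, and multiply $G$ by the corresponding functions $u_{r_j}$. By \eqref{fact}, the kernel becomes the tensor product of the $K_A$, over the stopped sets, times the factors for pairs in different sets. Let $Z$ be the product of these factors with $\cV$.

For $A$ in $\w_l$ put $h_A=\frac15r_A\sin s_l$. By \eqref{sep} and the properties of \eqref{rot}, $|z_{ij}^\pm|\ge5\max(h_A,h_{A'})$ for points in different sets $A,A'$. So $Z$ extends holomorphically to the polydisc in which each $z_j^\pm$, $j\in A$, moves by at most $h_A$. There Lemma~\ref{lem:ons} applies, with $10r_A$ in place of $r_A$, and gives
\[
\|Z\|\le\prod_Ar_A^{-\kappa_0q_A^2}(C/s_l)^{2N|A|}.
\]
By Cauchy's estimates, derivatives of bounded order in the variables of $A$, each multiplied by $r_A$, cost a bounded power of $C/s_l$. This holds simultaneously for all $A$.

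Now apply Lemma~\ref{lem:ren} to one set $A$ after the other. Only sets with $|A|\le N$ occur, so its constants are uniform. The functions $u_{r_j}$ contribute $r_A^{-2|A|}$, and $d_A-2|A|-\kappa_0q_A^2\ge-\kappa_1|A|$. The cell therefore contributes at most
\begin{equation}\label{cell}
\prod_l(C/s_l)^{Mn_l}\prod_jr_j^{-\kappa_1}\|g_j\|_{C^M}.
\end{equation}

\emph{Summation.} The proposition follows from \eqref{Ebound} and \eqref{cell}, once we know that \eqref{pou} may be inserted under the distribution $K_I$ of each block. That is, we need
\[
\la K_I,F\ra=\mathbb E\,\bigl\la K_I,F\textstyle\prod_ju_{r_j}(\cdot-y_j)\bigr\ra
\]
for scalar test functions $F$. For small $\kappa$ this is Fubini's theorem, because the measure $K_I$ gives no mass to configurations with $N+1$ coinciding points.

For $\kappa\in\Sigma$, the preceding step bounds the integrand by $C\prod r_j^{-\kappa_1}$, locally uniformly in $\kappa$, where $C$ now depends on $n$, $s$ and $F$. Indeed, replacing $\kappa$ by $\re\kappa$ changes the modulus of the factors between different sets by a bounded factor. We may then use Lemma~\ref{lem:ons} with $\beta^2=4\pi\re\kappa$, together with $\|\cV(\mu)\|\ge\|E(\mu)\|\ge C^{-1}$. Both sides are thus holomorphic in $\Sigma$, and they agree.
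\end{proof}

Choose $\gamma>1$ with $(\gamma-1)M+\kappa_1/2\le1-\delta$. For $\zeta\ge1$ put
\[
\|g\|_\zeta=\sup_\alpha\zeta^{-|\alpha|}(\alpha!)^{-\gamma}\|\partial^\alpha g\|_\infty ,
\]
and let $\cG$ be the Gevrey class of compactly supported $g$ with $\|g\|_\zeta<\infty$ for some $\zeta$. It is dense in $C_c^\infty$ and contains partitions of unity. It is stable under Poincar\'e transformations, and under multiplication by exponentials of functions which are locally in $\cG$.

\begin{prop}\label{prop:Y}
If all $g_j\in\cG$, then $Y_\w=\lim_{s\to0}Y_\w(s)$ exists in norm. With $M_1=2M+1$,
\[
\|Y_\w\|\le\prod_l(C\zeta/\theta)^{M_1n_l}\,n_l^{(1-\delta)n_l}\prod_j\|g_j\|_\zeta .
\]
\end{prop}
\begin{proof}
Expanding $D_j^k$ in Stirling numbers gives $\|D_j^kg\|_{C^M}\le(C\zeta)^{k+M}(k!)^\gamma\|g\|_\zeta$. Let $n=n_l$. We have
\[
\frac1{k!}\Bigl(\sum_{j\in\w_l}D_j\Bigr)^k=\sum_{|\alpha|=k}\prod_j\frac{D_j^{\alpha_j}}{\alpha_j!},
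\]
and this sum has at most $2^{k+n}$ terms. For $k\le Mn+1$, this operator therefore costs a factor of at most $(C\zeta)^{M_1n}n^{(\gamma-1)Mn}$ in Proposition~\ref{prop:main}. Now use \eqref{ds}, and apply \eqref{taylor} in each variable $s_l$, with order $Mn_l+1$ and $s_0=s_\theta$.
\end{proof}

\section{The interacting net}

\subsection{Convergence and unitarity}
We take $\psi$ in $\cG$, as well as all test functions in words and in charge distributions. Put $\Psi_\w=Y_\w\Omega$, with $L=1$ and $\theta=1$. The mirror image of a rotated word is a rotation of the adjoint word. So \eqref{gram} and Lemma~\ref{lem:bv} give
\begin{equation}\label{wick}
\la\Psi_{\w'^*},W(\mu)\Psi_\w\ra=e^{-\frac12\Delta_+(\mu^*,\mu)}\Bigl\la K_{\w'\w},\,G'\otimes G\prod_{j\in\w'}e^{-\beta\sigma_j\Delta_+(x_j,\mu)}\prod_{j\in\w}e^{-\beta\sigma_j\Delta_+(\mu^*,x_j)}\Bigr\ra
\end{equation}
if the charges of $\w'$, $\mu$ and $\w$ add up to zero. Otherwise the left side vanishes. In passing to the limit we used that the factors involving $\mu$ are smooth up to the real points. In particular, $\Psi_\w$ does not depend on the choices made in \eqref{rot}.

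Define the real solution $\Delta\mu$ by $i\Delta\mu(x)=\Delta_+(x,\mu)-\Delta_+(\mu^*,x)$. It is locally in $\cG$. Let $\w^\mu$ be the word $\w$ with $g_j$ replaced by $g_je^{-i\beta\sigma_j\Delta\mu}$. On the span $\cD$ of the vectors $W(\mu)\Psi_\w$, we let words act by
\begin{equation}\label{act}
\w'\,W(\mu)\Psi_\w=W(\mu)\Psi_{\w'^\mu\w}.
\end{equation}
In \eqref{wick}, moving a block from the right of $W(\mu)$ to its left multiplies its test functions by exactly the factors $e^{-i\beta\sigma_j\Delta\mu}$. Hence $\w$ and $\w^*$ are formal adjoints, and \eqref{act} is well defined. Comparing matrix elements between coherent vectors, we also find
\begin{equation}\label{Yw}
Y_\w=\w\,e^{-\theta P_0}\quad\text{on }\cD_0,
\end{equation}
for every splitting $\w=\w_1\cdots\w_L$ as in Section~\ref{sec:words}.

The interaction is $\int\bigl(g\,\no{e^{i\beta\Phi}}+\bar g\,\no{e^{-i\beta\Phi}}\bigr)$. Let $S_n(g)$ be $i^n/n!$ times the sum, over all signs, of the time ordered blocks with $n$ points. The test function is $g$ for $\sigma_j=1$ and $\bar g$ for $\sigma_j=-1$.

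\begin{prop}\label{prop:S}
For $g\in\cG$ and $\Psi\in\cD$ we have $\|S_n(g)\Psi\|\le C^{n+1}(n!)^{-\delta}$. The sum $S(g)=\sum_nS_n(g)$ extends to a unitary on $\cH_\bullet$, and
\begin{gather}
S(g_1+g+g_2)=S(g_1+g)S(g)^{-1}S(g+g_2)\quad\text{if }\supp g_1\cap J_-(\supp g_2)=\emptyset,\label{bog}\\
W(\mu)^*S(g)W(\mu)=S(ge^{-i\beta\Delta\mu}),\qquad U(\Lambda)S(g)U(\Lambda)^*=S(\Lambda_*g).\label{cov}
\end{gather}
\end{prop}
\begin{proof}
Take a product of a fixed number of coefficients $S_{n_i}(g_i)$ or their adjoints, of total order $n$. By \eqref{act} and Proposition~\ref{prop:Y}, it maps $\Psi$ to a vector of norm at most $C^{n+1}(n!)^{-\delta}$. All multiple series therefore converge absolutely on $\cD$, and it suffices to prove the assertions order by order. The relations \eqref{cov} follow from \eqref{act}, \eqref{wick} and the invariance of $K_\w$.

Since words have adjoints, unitarity and \eqref{bog} need only be tested between coherent vectors. There they are linear relations among the kernels $K_\w$, so by Lemma~\ref{lem:bv} we may take $\kappa$ small and real. The bare kernels \eqref{wightman} are those of ordered products of vertex operators of charge $\sqrt{4\pi\kappa}$, and they satisfy these relations pointwise almost everywhere. The counterterms multiply the series for $S(g)$ by
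\[
\exp\Bigl(-i\sum_{n\le N,\ n\text{ even}}\frac{c_n(\kappa)}{((n/2)!)^2}\int|g|^n\Bigr),
\]
and the series for its adjoint by the complex conjugate. This factor is a phase. It satisfies \eqref{bog}, because $g_1$ and $g_2$ have disjoint supports.
\end{proof}

Let $\cD^+\supset\cD_0$ be spanned by the vectors $S(g_1)^{\pm1}\cdots S(g_k)^{\pm1}E(\mu)$ with $g_i\in\cG$. For fixed supports, these vectors are convergent power series in $g_i,\bar g_i$ with respect to each norm $\|\cdot\|_\zeta$. In particular they are differentiable under translations, so they lie in the domains of $P_0$ and $P_1$. We put
\[
S_g(f)=S(g)^{-1}S(g+f),\qquad V_g(f)=-i\tfrac d{dz}S_g(zf)\big|_{z=0}.
\]
The interacting field $V_g(f)$ is symmetric on $\cD^+$ and real linear in $f$. By \eqref{bog}, both operators depend on $g$ only near $J_-(\supp f)$.

\subsection{Energy bounds}

\begin{prop}\label{prop:energy}
Let $g_l,f_l\in\cG$, $l=1,\dots,L$, be supported in squares as in Section~\ref{sec:words}, with $m=2$. Suppose that $\|g_l\|_\zeta,\|f_l\|_\zeta\le C_0$. Then, as forms on $\cD^+$,
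\[
\pm\sum_lV_{g_l}(f_l)\le\varepsilon P_0+CL(\zeta/\varepsilon)^{M_2}\qquad(0<\varepsilon\le1),
\]
where $M_2=M_1/\delta$ and $C$ is independent of $L$, $\zeta$ and $\varepsilon$.
\end{prop}
\begin{proof}
Call the sum $V$, and let $Z(z)=\prod_lS(g_l)^*S(g_l+zf_l)$. We continue $Z$ to complex $z$ by its power series, using $\bar g_l+z\bar f_l$ for the negative charges. It is unitary for real $z$, and $Z'(0)=iV$. By \eqref{Yw} and Proposition~\ref{prop:Y},
\[
\|Z(z)e^{-\theta P_0}\|\le e^B\quad(|z|\le1),\qquad B=CL(\zeta/\theta)^{M_2}.
\]

We interpolate in the manner of Stein. On the upper half of the unit disc let $\phi(z)=\frac2{\pi i}\log\frac{1+z}{1-z}$. Its real part is $0$ on the diameter and $1$ on the arc. For a unit vector $\Psi\in\cD_0$ put
\[
F(z)=e^{-B\phi(z)}\la\Psi,Z(z)e^{-\theta\phi(z)P_0}\Psi\ra .
\]
This function is holomorphic. It is bounded, because $\Psi\in e^{-\theta'P_0}\cD_0$ for some $\theta'>0$. On the boundary, apart from the two corners, $|F|\le1$. So $|F|\le1$ throughout. As $F(0)=1$, the derivative of $\re F(iy)$ at $y=0$ is nonpositive, which says
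\[
-\la\Psi,V\Psi\ra\le\tfrac4\pi\bigl(\theta\la\Psi,P_0\Psi\ra+B\bigr).
\]
Take $\theta=\pi\varepsilon/4$, and repeat the argument with $-f_l$.

The form $V$ on $\cD_0$ thus extends continuously to the form domain of $P_0$. On $\cD^+$ the extension agrees with the operator $V$, because $V$ is symmetric there and $\cD_0$ is a core for $P_0$.
\end{proof}

\begin{prop}\label{prop:smooth}
$S$ has a unique strongly continuous extension to all $g\in C_c^\infty$. The extension is unitary and satisfies \eqref{bog} and \eqref{cov}.
\end{prop}
\begin{proof}
Differentiating \eqref{cov} gives $S(g)^*P_0S(g)=P_0-V_g(\partial_tg)$ for $g\in\cG$. Let $\|g\|_\zeta\le C_0$, so that $\|\partial_tg\|_{C\zeta}\le C\zeta$, and put $M_3=2M_2+1$. By Proposition~\ref{prop:energy}, $S(g)^{\pm1}$ increases the expectation value of $P_0$ at most by a factor $2$ and an additive term $C\zeta^{M_3}$.

Now let $g\in C_c^\infty$, and take an integer $M_4>M_3$. Let $g_k$ be the mollification of $g$ at scale $2^{-k}$ by a function in $\cG$ whose moments of orders $1,\dots,M_4$ vanish. Put $f_k=2^{kM_4}(g_{k+1}-g_k)$. With $\zeta=C2^k$, the norms $\|g_k\|_\zeta$ and $\|f_k\|_\zeta$ are at most $C\|g\|_{C^{M_4}}$.

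Let $\Psi\in\cD^+$ be a unit vector of energy at most $C2^{kM_3}$. For $0\le z\le2^{-kM_4}$,
\[
\tfrac d{dz}\la S(g_k)\Psi,S(g_k+zf_k)\Psi\ra=i\la S(g_k+zf_k)^*S(g_k)\Psi,V_{g_k+zf_k}(f_k)\Psi\ra .
\]
By the energy estimate above and Proposition~\ref{prop:energy}, this is at most $C2^{kM_3}$ in modulus. Hence
\[
\|(S(g_{k+1})-S(g_k))\Psi\|^2\le C2^{k(M_3-M_4)}.
\]
Applied to $S(g_k)^*\Psi$, this gives the same bound for the adjoints.

So $S(g_k)$ and $S(g_k)^*$ converge strongly, uniformly on $C^{M_4}$-bounded sets with fixed support. The limit is unitary and continuous in $g$. For $g\in\cG$ it equals $S(g)$, since then $g_k\to g$ in some norm $\|\cdot\|_\zeta$. The relations extend by continuity.
\end{proof}

\subsection{The S-matrices in the DM representation}\label{sec:DM}
The operator $S(g)$ leaves each space $\cH_p=\bigoplus_{n\in\mathbb Z}\cF_{p+n\beta}$ invariant. The unitary $W(p\psi)$ is the shift by $p$. By \eqref{cov}, the restriction of $S(g)$ to $\cH_p$, shifted back to $\cH_0$, is $S(ge^{-i\beta p\Delta\psi})$. It is therefore strongly continuous in $p$, and $S(g)$ defines a decomposable unitary on $\cH=\int^\oplus_{[0,\beta)}\cH_p\,dp$. The same holds for $U(\Lambda)$. The relations \eqref{bog} and \eqref{cov}, the latter with $\mu$ a test function, hold on $\cH$ because they hold in each fibre.

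As in \cite{BFR}, test objects are pairs $F=(g,h)$ of a complex and a real test function, where $h$ is a source for $\Phi$. In accordance with Wick's theorem we put
\[
S(g,h)=e^{-\frac i2\la h,\Delta_Rh\ra}W(h)S(g^h),\qquad g^h=ge^{-i\beta\Delta_Rh}.
\]

\begin{thm}\label{thm:S}
Let $0<\beta^2<8\pi$. The $S(F)$ form a strongly continuous, Poincar\'e covariant family of unitaries on $\cH$ with the following properties.
\begin{enumerate}
\item For every $\delta<1-\beta^2/8\pi$ there is a Gevrey class $\cG$ such that, for $g\in\cG$, we have $S(g,0)=\sum_nS_n(g)$ on a dense domain, with $\|S_n(g)\Psi\|\le C^{n+1}(n!)^{-\delta}$.
\item $S(F_1+F+F_2)=S(F_1+F)S(F)^{-1}S(F+F_2)$ if $\supp F_1\cap J_-(\supp F_2)=\emptyset$.
\item $S(F)\in\fW(\cO)$ for every open $\cO\supset\supp F$.
\item $S(g,h+\Box k)=e^{i\la h,k\ra+\frac i2\la k,\Box k\ra}S(ge^{i\beta k},h)$ for real test functions $k$.
\item For $\beta^2<4\pi$ they coincide with the S-matrices of \cite{BFR}.
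\end{enumerate}
\end{thm}

Property (4) is the equation $\Box\Phi=-2\beta g\,\no{\sin\beta\Phi}$ in the unitary form of \cite{BuF}. In the proof we use Araki's theorem \cite{Araki}: in a Fock representation, the von Neumann algebras $\mathcal R(K)$ of closed real subspaces $K$ of the one-particle space satisfy
\begin{equation}\label{araki}
\mathcal R(K)'=\mathcal R(K'),\qquad\mathcal R(K_1)\cap\mathcal R(K_2)=\mathcal R(K_1\cap K_2),
\end{equation}
where $K'$ is the symplectic complement.

\begin{proof}
(1) Take the span of the vectors $W(f)(\Omega_0\otimes\xi)$, with $f\in\cG$ and $\xi\in L^2(\R)$ compactly supported. The bound of Proposition~\ref{prop:S} is uniform for $p$ in compact sets.

(2) The Weyl relations and \eqref{cov} give
\[
S(F)^{-1}S(F+F_2)=e^{-i\la h_2,\Delta_Rh\ra}S_{g^h}(k)\,S(0,h_2),\qquad k=(g+g_2)^he^{-i\beta\Delta_Ah_2}-g^h .
\]
The function $k$ is supported in $J_-(\supp F_2)$. Adding $F_1$ to $F$ changes neither $k$ nor the phase, and it changes $g^h$ only in $J_+(\supp F_1)$. By \eqref{bog} the expression is unchanged.

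(3) It suffices to treat $h=0$. The one-particle space of the DM representation is the completion of the real test functions in the norm given by $\|\hat f-a\hat\psi\|^2+a^2+\la f,\Delta\psi\ra^2$. One reads off that translations act on it as a strongly continuous group of bounded operators.

Let $X=\lim f_n$ be symplectically orthogonal to the test functions in $\cO$, and let $\rho$ be a mollifier with small support. Then $\Delta(\rho*f_n)\to0$ in $C^\infty$ near $\supp g$. By \eqref{cov} and continuity, $W(\rho*X)$ commutes with $S(g)$. Shrinking $\rho$, we see that $W(X)$ does too. Now apply \eqref{araki}.

(4) This follows from $\Delta_R\Box k=-k$ and $W(\Box k)=1$.

(5) Here $N=1$, so there are no counterterms. By the Cauchy determinant estimate of \cite{BR}, the kernel \eqref{wightman} is locally integrable for $0<\re\kappa<1$. It is therefore holomorphic there and equals $K_\w$. So the two constructions agree for $g\in\cG$, and both are continuous in $g$.
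\end{proof}

\begin{rem}\rm
The range cannot be enlarged if only a phase is renormalized. The second order kernel $(\x^2-t^2+i0)^{-\kappa}$ has a pole at $\kappa=2$ whose residue is a nonzero multiple of $\Box\delta$ \cite{GS}. By \eqref{wick}, for real $g$ its contribution in the coherent state $W(f)\Omega$ is proportional to $\int\bigl((\partial g)^2+\beta^2g^2(\partial\Delta f)^2\bigr)$. This depends on $f$, so no scalar counterterm removes it.
\end{rem}

\subsection{Local observables}
Fix $\lambda\in\R$. For a test function $g$ and an open set $\cU$, let $\fA_g(\cU)$ be the von Neumann algebra generated by the relative S-matrices $S_g(F)=S(g,0)^{-1}S((g,0)+F)$ with $\supp F\subset\cU$.

Let $\cO$ be a double cone, and let $g,g'$ both equal $\lambda$ near $\overline\cO$. We can write $g'-g=k_++k_-$, where $\supp k_\pm$ is disjoint from $J_\mp(\overline\cO)$. Theorem~\ref{thm:S}(2) then gives
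\begin{equation}\label{inter}
S_{g'}(F)=S_g(k_-)^{-1}S_g(F)S_g(k_-),\qquad\supp F\subset\cO .
\end{equation}
So $S_g(F)\mapsto S_{g'}(F)$ extends to a normal isomorphism. Identifying the algebras $\fA_g(\cO)$ by these isomorphisms, we obtain a von Neumann algebra $\fA_\lambda(\cO)$ with representations $\pi_g$ onto $\fA_g(\cO)$.

\begin{thm}\label{thm:net}
For $0<\beta^2<8\pi$ and $\lambda\in\R$, the algebras $\fA_\lambda(\cO)$ form a net with normal embeddings which has the following properties.
\begin{description}
\item[Locality] Algebras of spacelike separated double cones commute.
\item[Covariance] The Poincar\'e group acts by isomorphisms $\alpha_\Lambda:\fA_\lambda(\cO)\to\fA_\lambda(\Lambda\cO)$, compatible with the embeddings, and $\Lambda\mapsto\alpha_\Lambda(A)$ is $\sigma$-weakly continuous.
\item[Time-slice axiom] If an open set $\cU\subset\cO$ contains a smooth spacelike Cauchy surface of $\cO$, then $\fA_g(\cU)=\fA_g(\cO)$.
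\end{description}
\end{thm}
\begin{proof}
The embeddings are the inclusions obtained by using one $g$ for both regions. For spacelike supports, Theorem~\ref{thm:S}(2) gives $S_g(F_1)S_g(F_2)=S_g(F_1+F_2)=S_g(F_2)S_g(F_1)$. Define $\alpha_\Lambda$ by $\pi_{\Lambda_*g}(\alpha_\Lambda A)=U(\Lambda)\pi_g(A)U(\Lambda)^*$. Continuity follows from \eqref{inter} and the continuity of $S$.

For the last assertion write the surface as $\{T=0\}$, where $T$ is a Cauchy time function of $\cO$. Let $K'\subset\cO$ be a compact neighbourhood of $\supp F$. After rescaling $T$, the set $\cU$ contains the part of $J_+(K')\cup J_-(K')$ with $|T|\le4$. By factorization we may assume that $F$ is supported in $\{T>-1\}$ or in $\{T<1\}$. The second case is the time reverse of the first, because the advanced relative S-matrices are the conjugates of the retarded ones by $S(g,0)$. So we consider the first case.

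Let $K\subset K'\cap\{T>-1\}$ be a compact neighbourhood of $\supp F$, and let $Z=J_-(K)\cap\{-3\le T\le-2\}$. Choose $k$ supported in $\cU\cap\{T<-1\}$ and equal to $g$ near $Z$, and put $g'=g-k$. Then $\fA_{g'}(\cU)=\fA_g(\cU)$ and $S_g(F)=S_{g'}(k)^{-1}S_{g'}(F)S_{g'}(k)$. It suffices to show that $S_{g'}(F)\in\fA_{g'}(\cU)$.

As $g'$ vanishes near $Z$, there are test functions $g_\pm$ with the following properties. The function $g_-$ equals $g'$ near the part of $J_-(K)$ below $Z$, and $J_-(\supp g_-)$ misses the rest of $J_-(K)$. The function $g_+$ is supported in the interior of $J_-(K)$ above $Z$. Finally, $g'=g_++g_-$ near $J_-(\supp F)$. Then
\[
S_{g'}(F)=S(g_-)^{-1}S_{g_+}(F)S(g_-),\qquad S_{g'}(0,h)=S(g_-)^{-1}S(0,h)S(g_-)\quad(\supp h\subset Z).
\]
By Theorem~\ref{thm:S}(3) and the time-slice property of the wave equation, $S_{g_+}(F)$ lies in the von Neumann algebra generated by these $S(0,h)$. This completes the proof.
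\end{proof}

\section{The Thirring observables and their vacuum}

The shift $\Phi\to\Phi+c$ is implemented on $\cH$ by $e^{icp}$. For $c=2\pi/\beta$ this operator commutes with all $S(g)$ and $U(\Lambda)$, so the shift acts on the net. Let $\fB_\lambda(\cO)\subset\fA_\lambda(\cO)$ be the fixed points, and let $\fB_\lambda$ be their $C^*$-inductive limit.

By \cite[Section 4]{BFR}, $\no{\cos\beta\Phi}$ is a multiple of the mass term of the Thirring model with coupling $4\pi^2/\beta^2-\pi$, and the periodic observables are the observables of that model. The results of Section 4 thus give the convergence of its mass expansion, and its net of observables, for all couplings greater than $-\pi/2$. The purpose of this section is to prove the following theorem.

\begin{thm}\label{thm:vac}
For $0<\beta^2<8\pi$ and $\lambda\in\R$, the algebra $\fB_\lambda$ has a Poincar\'e invariant state which is normal on every $\fB_\lambda(\cO)$. In its GNS representation the Poincar\'e group acts strongly continuously, and the energy-momentum spectrum lies in the closed forward light cone.
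\end{thm}

Let $\fW_\beta(\cO)\subset\fW(\cO)$ be the periodic elements, and let $\fW_0(\cO)$ be the elements invariant under all shifts. By \eqref{araki}, $\fW_0(\cO)$ is generated by the $W(f)$ with $\int f=0$ and $\supp f\subset\cO$. Fourier expansion in $c$ then shows that $\fW_\beta(\cO)$ is generated by those with $\int f\in\beta\mathbb Z$.

The representations of these generators, and of the $S(g)$ with $\supp g\subset\cO$, on the fibres $\cH_p$ are all equivalent. They are intertwined by $W(p\psi')$, where $\psi'$ has integral $1$ and is supported spacelike to $\cO$. Hence $\fW_\beta(\cO)$ acts normally on $\cH_\bullet$. We may therefore regard $\pi_g$ as a normal representation of $\fB_\lambda(\cO)$ on $\cH_\bullet$, and we work on that space from now on. Note that $S_g$ and $\pi_g$ make sense for every smooth $g$ which vanishes at early times.

\subsection{Hamiltonians}
Let $|v|<1$. Let $g$ be real and locally in $\cG$. Suppose that it vanishes at early times and that $\dot g=(\partial_t+v\partial_\x)g$ has compact support. With $g_t$ the translate of $g$ by $(t,vt)$, put
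\[
U_g(t)=S_g(g_t-g)\,U(t,vt).
\]
Since $S_g(f)S_{g+f}(f')=S_g(f+f')$, this is a unitary group. It leaves $\cD^+$ invariant and is differentiable there. So $\cD^+$ is a core for its generator
\[
H_g=P_0-vP_1-V_g(\dot g).
\]
Call an observable \emph{later} than a set if the future of its localization region misses that set. The definitions and \eqref{inter} give three facts.
\begin{enumerate}
\item[(a)] $U_g(t)$ implements $\alpha_{(t,vt)}$ in $\pi_g$, as long as the observable stays later than $\supp\dot g$ and in the interior of $\{g=\lambda\}$.
\item[(b)] For real $k\in\cG$, $H_{g+k}=S_g(k)^{-1}H_gS_g(k)$. The same unitary relates $\pi_{g+k}$ to $\pi_g$ on observables later than $\supp k$.
\item[(c)] If $g$ has velocity $0$ and $\Lambda$ is the boost with velocity $v$, then $U(\Lambda)H_gU(\Lambda)^*=\Gamma H_{\Lambda_*g}$, where $\Gamma=(1-v^2)^{-1/2}$.
\end{enumerate}

Fix a real Gevrey function $\vartheta$ with $\vartheta(t)=0$ for $t\le0$ and $\vartheta(t)=1$ for $t\ge1$. For $L\ge1$ put
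\[
\chi_L(\x)=\vartheta(L+1-\x)\,\vartheta(L+1+\x),\qquad g_{L,v}=\lambda\,\vartheta(t)\,\chi_{\Gamma L}\bigl(\Gamma(\x-vt)\bigr).
\]
Let $H_{L,v}$ be the corresponding Hamiltonian and $\cE(L,v)$ the infimum of its spectrum. The boost of $g_{\Gamma L,0}$ differs from $g_{L,v}$ by an element of $\cG$. So (b) and (c) give
\begin{equation}\label{boostE}
\cE(L,v)=\Gamma^{-1}\cE(\Gamma L,0).
\end{equation}

\begin{lemma}\label{lem:dens}
There are constants $\mathsf e$ and $C_0$, independent of $v$, with the following properties. First, $\cE(L,v)=\mathsf eL+o(L)$. Second, if unit vectors $\Psi_L\in\cD^+$ satisfy $\la H_{L,v}\ra\le\mathsf eL+o(L)$ for some $v$, then for large $L$
\begin{equation}\label{almost}
\la H_{L,0}\ra\le\mathsf eL+o(L),\qquad\la P_0\ra\le C_0L .
\end{equation}
\end{lemma}
\begin{proof}
Write $H_{L,v}=P_0-vP_1+B_{L,v}$, and cut $\dot g_{L,v}$ into pieces $f$ of unit spatial length. Each $V_g(f)$ depends on $g$ only near the past of $\supp f$. The pieces can be sorted into a bounded number of families to which Proposition~\ref{prop:energy} applies. All but a bounded number of the terms are the same for $v$ as for $0$. Hence, locally uniformly in $v$,
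\[
\pm B_{L,v}\le\varepsilon P_0+CL\varepsilon^{-M_2},\qquad\pm(B_{L,v}-B_{L,0})\le\varepsilon P_0+C\varepsilon^{-M_2}.
\]
The first inequality shows that $|\cE(L,v)|\le CL$. It also shows that $\la H_{L,v}\ra=O(L)$ implies $\la P_0\ra=O(L)$. For such vectors the second, with $\varepsilon=L^{-c}$ and $c=1/(M_2+1)$, gives for all $v'$
\begin{equation}\label{affine}
\la H_{L,v'}\ra=\la H_{L,0}\ra-v'\la P_1\ra+O(L^{1-c}).
\end{equation}

Insert an approximate minimizer of $H_{L,0}$, and choose the sign of $v'$ so that $v'\la P_1\ra\ge0$. By \eqref{boostE},
\[
\frac{\cE(\Gamma L,0)}{\Gamma L}\le\frac{\cE(L,0)}L+CL^{-c}\qquad(1\le\Gamma\le2).
\]
The errors are summable along $L,2L,4L,\dots$, so $\cE(L,0)/L$ has a limit $\mathsf e$. By \eqref{boostE}, $\cE(L,v)/L$ has the same limit.

For the vectors $\Psi_L$, the right side of \eqref{affine} is at least $\mathsf eL-o(L)$ for every $v'$, and at most $\mathsf eL+o(L)$ for $v'=v$. Taking $v'$ on either side of $v$, we find $\la P_1\ra=o(L)$. This gives the first part of \eqref{almost}. The second part follows from the bound on $B_{L,0}$.
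\end{proof}

\subsection{Local compactness}

\begin{lemma}\label{lem:comp}
Let $A_k\in\fW_\beta(\cO)$, with $0\le A_k\le1$ and $A_k\to0$ weakly. Then $\phi(A_k)\to0$ uniformly over the states
\[
\phi(A)=\frac1{2L}\int_{-L}^L\la\Psi,U(0,\x)AU(0,\x)^*\Psi\ra\,d\x ,
\]
where $L\ge1$ and $\Psi\in\cD^+$ is a unit vector with $\la P_0\ra\le C_0L$.
\end{lemma}
\begin{proof}
Let $j$ be either chiral derivative of $\Phi$, regarded as a field on a light ray, and let $j^-$ be its annihilation part. The energy $P_0$ is a positive multiple of the sum of the two integrals $\int j^{-*}j^-$. So $\int_I\phi(j^{-*}j^-)\le C$ for every bounded interval $I$, uniformly in $\phi$.

Choose a real $\chi\in C_c^\infty(\R)$ which equals $1$ on both light ray projections of $\cO$, and for which $\tilde\chi=(1-\chi^2)^{1/2}$ is smooth. Let $e_n$ be the Fourier modes of the compactified light ray, numbered so that $J_n=j(e_n)$ annihilates $\Omega$ for $n\ge1$. On $\cF_0$ the conformal Hamiltonian $\sum_{n\ge1}J_n^*J_n$, summed over both chiralities, has compact resolvent.

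For a vector $\Psi$ and a test function $F$, the commutation relations give
\[
\|j(F)\Psi\|^2\le2\|j^-(F)\Psi\|^2+2\|j^-(\bar F)\Psi\|^2+2\|j(F)\Omega\|^2\|\Psi\|^2 .
\]
The norms $\|j(\chi e_n)\Omega\|$ decrease rapidly as $n\to+\infty$. Bessel's inequality therefore yields
\begin{equation}\label{bessel}
\sum_{n\ge1}\phi\bigl(j(\chi e_n)^*j(\chi e_n)\bigr)\le C,\qquad\phi\bigl(j(\chi)^2\bigr)\le C .
\end{equation}

Let $b$ be a real test function with integral $1$, supported outside $\supp\chi$. For smooth $F$ on the circle put $F^b=F-\int bF$, and define on $\cH_\bullet\otimes\cF_0$
\[
\tilde j(F)=j(\chi F^b)\otimes1+1\otimes j(\tilde\chi F^b).
\]
Since $\chi^2+\tilde\chi^2=1$, this field has the commutation relations of $j$. It vanishes on constants, and it equals $j(F)\otimes1$ if $F$ is supported where $\chi=1$.

The sequences $\int be_n$ and $\|j(\tilde\chi e_n)\Omega\|$ also decrease rapidly. So by \eqref{bessel}, in the product of $\phi$ with the vacuum, $\sum_{n\ge1}\tilde j(e_n)^*\tilde j(e_n)$ has expectation value at most $C$. By the Stone-von Neumann theorem, the restriction of this state to finitely many modes is given by a density matrix, which we extend by the vacuum on the other modes. These density matrices on $\cF_0$ have conformal energy at most $C$, so they lie in a fixed norm compact set. A limit point reproduces the state of $\tilde j$ on trigonometric polynomials, and by continuity on all smooth $F$. It therefore agrees with $\phi$ on $\fW_0(\cO)$. This proves the lemma for $A_k\in\fW_0(\cO)$.

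On $\fW_\beta(\cO)$ the shift by $c$ is implemented by the exponential of a multiple of $ic\,j(\chi)$. By \eqref{bessel} it changes $\phi$ by at most $C|c|$ in norm. Up to a uniformly small error, we may thus replace $A_k$ by its Fej\'er mean of some fixed order with respect to the shifts. This mean is a finite combination of Fourier components $A_{k,q}$, which tend to $0$ strongly. Finally, $|\phi(A_{k,q})|^2\le\phi(A_{k,q}^*A_{k,q})$ and $A_{k,q}^*A_{k,q}\in\fW_0(\cO)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vac}}
Let $\pi$ be the representation $\pi_g$ for $g=\lambda\vartheta(t)$. For $\cO\subset\{t>1\}$ it maps $\fB_\lambda(\cO)$ into $\fW_\beta(\cO')$ for a larger double cone $\cO'$. For $A\in\fB_\lambda(\cO)$ and $|\x|\le L-C$, with $C$ depending on $\cO$ and $v$, we have
\[
\pi_{g_{L,v}}(\alpha_{(0,\x)}A)=U(0,\x)\pi(A)U(0,\x)^*.
\]
We call a translation invariant state $\omega$ of $\fB_\lambda$ \emph{admissible} if, for $A$ localized in $\{t>1\}$,
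\begin{equation}\label{adm}
\omega(A)=\Lim_{L\to\infty}\frac1{2L}\int_{-L}^L\la\Psi_L,U(0,\x)\pi(A)U(0,\x)^*\Psi_L\ra\,d\x .
\end{equation}
Here the limit is taken along an ultrafilter, and the unit vectors $\Psi_L\in\cD^+$ satisfy \eqref{almost}.

\emph{Admissible states are locally normal.} By Lemma~\ref{lem:comp} and translation invariance, $\omega(A_k)\to0$ for every sequence $A_k\downarrow0$ in $\fB_\lambda(\cO)$. The convergence is uniform over all admissible $\omega$. Since $\fB_\lambda(\cO)$ has separable predual, this implies normality.

\emph{Admissible states have positive energy.} Let $A$ be localized in $\{t>1\}$ and norm differentiable under time translations, with derivative $\dot A$. For small $\varepsilon$, the elements $X_1=\varepsilon A$ and $X_0=(1-\varepsilon^2A^*A)^{1/2}$ have the same properties, and $\sum_aX_a^*X_a=1$.

Take mutually spacelike translates $X_{a,l}$ at equally spaced positions in $|\x|\le L-C$, represented by $\pi_{g_{L,0}}$. By (a) they preserve the domain of $H_{L,0}$, and $[H_{L,0},X_{a,l}]=-i\dot X_{a,l}$. The vectors $\prod_lX_{a_l,l}\Psi_L$, for all choices of the $a_l$, define a mixed state. By locality its energy is
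\[
\la\Psi_L,H_{L,0}\Psi_L\ra-i\sum_{l,a}\la\Psi_L,X_{a,l}^*\dot X_{a,l}\Psi_L\ra ,
\]
and this is at least $\cE(L,0)$. By \eqref{almost}, the second term is at least $-o(L)$.

Averaging over the offset of the positions and dividing by $L$, we obtain $-i\sum_a\omega(X_a^*\dot X_a)\ge0$. The term of order $\varepsilon^2$ is $-i\omega(A^*\dot A)+\frac i2\frac d{dt}\omega(\alpha_{(t,0)}(A^*A))$, and the derivative vanishes. Hence
\begin{equation}\label{ground}
-i\,\omega(A^*\dot A)\ge0 .
\end{equation}
By translation invariance this holds for all local differentiable $A$.

\emph{There is a state all of whose boosts are admissible.} Since $\cD^+$ is a core, we can choose unit vectors $\Psi_L\in\cD^+$ with
\[
\|(H_{L,0}-\cE(L,0))\Psi_L\|\le L^{-2}.
\]
By (a), expectation values in $\Psi_L$ change by only $O(1/L)$ under time translations of size $O(L)$ within $\{t>1\}$. So \eqref{adm} defines a functional which is invariant under translations within $\{t>1\}$. It extends to an admissible state $\omega_0$.

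Let $\Lambda$ be the boost with velocity $v$, and put $L'=L/\Gamma$. The function $k=g_{L',v}-\Lambda_*g_{L,0}$ lies in $\cG$ and is supported in $|t|\le CL$. By (b) and (c), the vectors
\[
\Psi'_{L'}=S_{\Lambda_*g_{L,0}}(k)^{-1}U(\Lambda)\Psi_L\in\cD^+
\]
satisfy $\|(H_{L',v}-\cE(L',v))\Psi'_{L'}\|\le L^{-2}$. By Lemma~\ref{lem:dens} they satisfy \eqref{almost}.

Let $A$ be localized in $\{t>1\}$, and let $|\x|\le L'-C$. Consider the expectation value of $\pi_{g_{L',v}}(\alpha_{(0,\x)}A)$ in $\Psi'_{L'}$. Up to $O(1/L)$, we may move the observable along $(1,v)$ for a time of order $L$, until it is later than $\supp k$. By (b) and covariance, the expectation value then equals
\[
\la\Psi_L,\pi_{g_{L,0}}(\alpha_{(t',\Gamma\x)}\alpha_\Lambda^{-1}A)\Psi_L\ra
\]
for some $t'$ of order $L$. Up to $O(1/L)$, we may now replace $t'$ by a large constant. Averaging over $\x$ shows that $\omega_0\circ\alpha_\Lambda^{-1}$ has the form \eqref{adm} with the vectors $\Psi'_{L'}$. So it is admissible.

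\emph{Conclusion.} Average $\omega_0\circ\alpha_\Lambda$ over the rapidities in $[-T,T]$, and let $\omega$ be a weak-$*$ limit point as $T\to\infty$. Then $\omega$ is Poincar\'e invariant and satisfies \eqref{ground}. It is locally normal, because the normality of admissible states is uniform.

Local normality and Theorem~\ref{thm:net} give the strong continuity of the Poincar\'e group in the GNS representation. The vectors created from the vacuum by local differentiable elements form a dense domain, invariant under time translations, and hence a core for the Hamiltonian. So the Hamiltonian is nonnegative by \eqref{ground}. By Lorentz invariance, the joint spectrum lies in the closed forward light cone. \qed

\section{Conclusion and Outlook}

The Lorentzian construction of the sine-Gordon net extends from the ultraviolet finite regime to the whole range $\beta^2<8\pi$, and in this range the Thirring observables have a vacuum representation. No auxiliary mass, smallness of the coupling or correlation inequality is needed.

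Several questions remain. For $\beta^2\ge4\pi$ the series for $S(g)$ has been shown to converge only for Gevrey couplings, although $S(g)$ exists for all smooth ones. We have not shown that the vacuum is unique or that it has a mass gap. Nor have we extended it to the non-periodic observables of $\fA_\lambda$. Such an extension is expected to exist for $\lambda\ne0$ and to break the shift symmetry, so it requires infrared information which our estimates do not contain. A mass gap would open the way to scattering theory, and to a comparison with the factorizing S-matrix of the model.

\appendix
\section{An integral over near neighbour distances}

\begin{lemma}\label{lem:vol}
Let $\mathbb D$ be a disc, let $\rho_j$ be as in \eqref{stop}, and assume \eqref{N}. Then
\[
\int_{\mathbb D^n}\prod_j\rho_j(x)^{-\kappa_1}\,dx\le C^nn^{\kappa_1n/2}.
\]
\end{lemma}
\begin{proof}
We may assume $n>N$, drop the truncation of $\rho_j$ at a cost $C^n$, and ignore ties. Go through the points in order of increasing $\rho_j$. Call $x_j$ a \emph{centre} if its distance from all earlier centres exceeds $4\rho_j$. Each centre forms a \emph{group} with its $N$ nearest neighbours. The discs of radius $\rho_j$ about the centres are disjoint. So the groups are disjoint, and $\sum\rho_j^2\le C$, the sum being over the centres.

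A point $x_i$ which is not a centre lies within $4\rho_i$ of a centre $x_{j'}$ with $\rho_{j'}\le\rho_i$. If $x_i$ belongs to the group of $x_j$, then $\rho_i\ge\rho_j/2$. For otherwise $x_{j'}$ would be an earlier centre within $3\rho_j$ of $x_j$.

Suppose that there are $m$ groups. They can be chosen in at most $n^{m(N+1)}/m!\le e^nn^{mN}$ ways. Since $\kappa_1<2$, the integral over a point outside the groups is at most
\[
C\int_{\mathbb D}\operatorname{dist}(x,\text{centres})^{-\kappa_1}dx\le Cm^{\kappa_1/2}\le Cn^{\kappa_1/2}.
\]
Put $d=2N-(N+1)\kappa_1$, which is positive by \eqref{N}. The integral over the groups is at most
\[
C^n\int_{\sum\rho_j^2\le C}\prod_{j=1}^m\rho_j^{d-1}d\rho_j\le\frac{C^n}{\Gamma(1+md/2)}\le C^nn^{-md/2},
\]
where $\Gamma$ is Euler's function. The total exponent of $n$ is
\[
mN-\frac{md}2+\bigl(n-m(N+1)\bigr)\frac{\kappa_1}2=\frac{n\kappa_1}2 .
\]
Summing over $m\le n$ completes the proof.
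\end{proof}

\begin{thebibliography}{99}
\bibitem{Araki} H.~Araki, ``A lattice of von Neumann algebras associated with the quantum theory of a free Bose field,'' J. Math. Phys. {\bf 4} (1963) 1343.
\bibitem{BFR} D.~Bahns, K.~Fredenhagen, K.~Rejzner, ``Local nets of von Neumann algebras in the Sine-Gordon model,'' arXiv:1712.02844.
\bibitem{BPR} D.~Bahns, N.~Pinamonti, K.~Rejzner, ``Equilibrium states for the massive Sine-Gordon theory in the Lorentzian signature,'' arXiv:2103.09328.
\bibitem{BR} D.~Bahns, K.~Rejzner, ``The quantum Sine Gordon model in perturbative AQFT,'' arXiv:1609.08530.
\bibitem{BW} R.~Bauerschmidt, C.~Webb, ``The Coleman correspondence at the free fermion point,'' J. Eur. Math. Soc. {\bf 26} (2024).
\bibitem{BGN} G.~Benfatto, G.~Gallavotti, F.~Nicol\`o, ``On the massive sine-Gordon equation in the first few regions of collapse,'' Commun. Math. Phys. {\bf 83} (1982) 387.
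\bibitem{Bha} D.~Bhattacharya, ``The marginal sine-Gordon field theory,'' arXiv:2611.29024.
\bibitem{BRV} B.~Bonnefont, H.~Rajam\"aki, V.~Vargas, ``Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model,'' arXiv:2610.32927.
\bibitem{BF} R.~Brunetti, K.~Fredenhagen, ``Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds,'' Commun. Math. Phys. {\bf 208} (2000) 623.
\bibitem{BuF} D.~Buchholz, K.~Fredenhagen, ``A C*-algebraic approach to interacting quantum field theories,'' Commun. Math. Phys. {\bf 377} (2020) 947.
\bibitem{CF} B.~Chilian, K.~Fredenhagen, ``The time slice axiom in perturbative quantum field theory on globally hyperbolic spacetimes,'' Commun. Math. Phys. {\bf 287} (2009) 513.
\bibitem{Coleman} S.~Coleman, ``Quantum sine-Gordon equation as the massive Thirring model,'' Phys. Rev. D {\bf 11} (1975) 2088.
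\bibitem{DM} J.~Derezi\'nski, K.~A.~Meissner, ``Quantum massless field in 1+1 dimensions,'' Lect. Notes Phys. {\bf 690} (2006) 107.
\bibitem{EG} H.~Epstein, V.~Glaser, ``The role of locality in perturbation theory,'' Ann. Inst. H. Poincar\'e A {\bf 19} (1973) 211.
\bibitem{FC} M.~B.~Fr\"ob, D.~Cadamuro, ``Local operators in the Sine-Gordon model: $\partial_\mu\phi\,\partial_\nu\phi$ and the stress tensor,'' arXiv:2205.09223; ``A quantum energy inequality in the Sine-Gordon model,'' arXiv:2212.07377.
\bibitem{Fro} J.~Fr\"ohlich, ``Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems,'' Commun. Math. Phys. {\bf 47} (1976) 233.
\bibitem{FP} J.~Fr\"ohlich, Y.~M.~Park, ``Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems,'' Commun. Math. Phys. {\bf 59} (1978) 235.
\bibitem{FS} J.~Fr\"ohlich, E.~Seiler, ``The massive Thirring-Schwinger model (QED$_2$): convergence of perturbation theory and particle structure,'' Helv. Phys. Acta {\bf 49} (1976) 889.
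\bibitem{GS} I.~M.~Gel'fand, G.~E.~Shilov, ``Generalized Functions, Vol.~1,'' Academic Press (1964).
\bibitem{GJ} J.~Glimm, A.~Jaffe, ``The $\lambda(\varphi^4)_2$ quantum field theory without cutoffs III. The physical vacuum,'' Acta Math. {\bf 125} (1970) 203.
\bibitem{GM} M.~Gubinelli, S.-J.~Meyer, ``The FBSDE approach to sine-Gordon up to $6\pi$,'' arXiv:2401.13648.
\bibitem{Hor} L.~H\"ormander, ``The Analysis of Linear Partial Differential Operators I,'' Springer (1990).
\bibitem{LRV} H.~Lacoin, R.~Rhodes, V.~Vargas, ``A probabilistic approach of ultraviolet renormalization in the boundary Sine-Gordon model,'' Probab. Theory Relat. Fields {\bf 185} (2023) 1.
\bibitem{NRS} F.~Nicol\`o, J.~Renn, A.~Steinmann, ``On the massive sine-Gordon equation in all regions of collapse,'' Commun. Math. Phys. {\bf 105} (1986) 291.
\bibitem{Pel} J.~Pelai\v c, preprint (2025) on the massive sine-Gordon measure on the torus, as described in \cite[Section 1]{BRV}.
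\bibitem{Zim} W.~Zimmermann, ``The power counting theorem for Minkowski metric,'' Commun. Math. Phys. {\bf 11} (1968) 1.
\end{thebibliography}
\end{document}
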